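\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\tG}{\widetilde G}
\newcommand{\tK}{\widetilde K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title[Water waves without the geometric control condition]{Exact controllability of water waves without the geometric control condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

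\begin{document}

\begin{abstract}
We consider periodic gravity-capillary water waves controlled by a pressure on part of the free surface. For fluids of dimension three and higher, exact controllability has been known only under the geometric control condition, and the equation linearized at rest can fail to be controllable without it. We show that the nonlinear equation needs no such condition. Any two smooth states with the same volume can be joined exactly, in any time, from any nonempty open set. The proof uses a second order expansion and Runge approximation to corrugate the surface until all of its geodesics cross the control region.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the generation of water waves by a pressure applied to a small part of the free surface. We begin with the model. Let $d\ge1$ and $\T^d=(\R/2\pi\mathbb Z)^d$. An incompressible, irrotational fluid occupies
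\[
\Omega_\eta=\{(x,y)\in\T^d\times\R:\ b(x)<y<\eta(x)\},
\]
where the bottom $b$ is either a smooth negative function or $-\infty$. The elevation $\eta$ and the trace $\psi$ of the velocity potential satisfy
\begin{equation}\label{WW}
\begin{cases}
\p_t\eta=G(\eta)\psi,\\
\p_t\psi+N(\eta,\psi)+g\eta-\sigma H(\eta)=P.
\end{cases}
\end{equation}
Here $g\ge0$ is gravity, $\sigma>0$ is the surface tension, $P$ is the exterior pressure, and
\begin{equation}\label{N}
N(\eta,\psi)=\frac{|\nabla\psi|^2}2-\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},\qquad
H(\eta)=\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}.
\end{equation}
The Dirichlet-to-Neumann (DN) map is $G(\eta)\psi=(\p_y\Phi-\nabla\eta\cdot\nabla_x\Phi)|_{y=\eta}$, where $\Phi$ is the harmonic function of finite energy in $\Omega_\eta$ with trace $\psi$ and zero normal derivative on the bottom. In infinite depth, $G(0)=(-\Delta)^{1/2}$. We abbreviate \eqref{WW} as $\p_tu=\cF(u)+(0,P)$, with $u=(\eta,\psi)$.

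The mean of $\eta$ is conserved, and we normalize it to zero. A \emph{state} is a pair $(\eta,\psi)$ of smooth real functions with $\int\eta=0$ and $\eta>b$. Fix a nonempty open set $\omega\subset\T^d$. A \emph{controlled trajectory} on $[0,T]$ is a path of states $u\in C^1([0,T];C^\infty(\T^d))$ that solves \eqref{WW} for some $P\in C([0,T];C^\infty(\T^d))$ with compact support in $(0,T)\times\omega$. Adding a constant to $\psi$ preserves \eqref{WW} and does not change the flow of the fluid.

The control of linear water waves goes back to Reid and Russell \cite{RR,Reid}. For the nonlinear system, Alazard, Baldi and Han-Kwan \cite{ABH} proved exact controllability of small data for $d=1$, in any time and from any $\omega$. Zhu \cite{Zhu} extended this to all $d$, for small data and a flat bottom, under the \emph{geometric control condition} (GCC) that every straight line of $\T^d$ enters $\omega$. He also proved that the GCC is necessary for the equation linearized at rest, when $d=2$ and $b=-\infty$. Recent small data results for $d=1$ treat bottom topography and constant vorticity \cite{HP} and hydroelastic waves \cite{WY}. For stabilization, see \cite{Alazard,DZ}.

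The GCC excludes the simplest wave maker for a three-dimensional fluid, namely a pressure acting on a small disc. To our knowledge, exact controllability from such a set has been open even for arbitrarily small data.

\subsection{Main result}
We show that the nonlinear system requires no assumption on the control region.

\begin{thm}\label{main}
Let $d\ge1$ and $T>0$, and let $\omega\subset\T^d$ be any nonempty open set.
\begin{enumerate}
\item[(a)] For any two states $u_0,u_1$ there is a controlled trajectory on $[0,T]$ with $u(0)=u_0$ and $u(T)=u_1$, the latter up to an additive constant in $\psi$.
\item[(b)] For every sufficiently large $m$ there are $s$ and $\delta>0$ such that the same conclusion holds for all $u_i=(\eta_i,\psi_i)\in H^s\times H^s$ with $\int\eta_i=0$ and $\|u_i\|_{H^s}<\delta$, $i=0,1$. In this case $u\in C^1([0,T];H^m)$ and $P\in C([0,T];H^m)$.
\end{enumerate}
\end{thm}

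\begin{rmk}
Our controls are not small, even when the data are. Moreover, part (b) loses derivatives, whereas \cite{Zhu} loses none under the GCC.

A loss of derivatives does not rescue the linearized equation, so the theorem describes a nonlinear effect. To see this, let $d=2$ and $b=-\infty$, and suppose that $\omega$ misses a strip $\{|x_2|<\delta\}$. The linearization at rest has solutions with elevation
\[
\zeta_k=\operatorname{Re}\big(e^{ikx_1}e^{-it\varpi(k,D_{x_2})}\varphi(x_2)\big),\qquad \varpi(\xi)=(g|\xi|+\sigma|\xi|^3)^{1/2},
\]
where $\varphi\in C_c^\infty(-\delta,\delta)$. We have $\p_{\xi_2}\varpi(k,0)=0$ and $\p^j_{\xi_2}\varpi(k,0)=O(k^{3/2-j})$. Taylor expansion in $\xi_2$ therefore gives $\zeta_k=O(k^{-\infty})$ on $[0,T]\times\omega$. By duality, this rules out linear controllability with any finite loss.
\end{rmk}

Our starting point is an idea that Lai and Ohm \cite{LO} used for an inverse problem. They expand a nonlinear fractional equation in a small parameter. The first order term solves a linear nonlocal equation and can be made arbitrary by the unique continuation and Runge approximation properties of \cite{GSU}. It then enters the higher order equations through the nonlinearity, which in particular contains a quadratic gradient term. In \eqref{WW} the corresponding objects are $G(\eta)$ and $N$. A large, short pulse $\phi$ supported in $\omega$ produces a normal velocity $G(\eta)\phi$ that is nearly arbitrary outside $\omega$. At second order, its square acts as a pressure on the whole surface. The use of large, short controls follows \cite{AS,DN}.

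This gives only approximate control, and does not by itself remove the high frequency obstruction. For that we observe that short capillary waves follow the geodesics of the \emph{actual} surface, whose shape we can now choose. We say that a surface $\eta$ satisfies the GCC in $\omega$ if every geodesic of its graph passes over $\omega$. We prove that for every $\omega$ there are such surfaces, of arbitrarily small height. They are built from nested corrugations, reminiscent of those of Nash \cite{Nash}.

It remains to control the linearization along a large trajectory that passes through such a surface. This is an instance of Coron's return method \cite{Coron}. The results of \cite{ABH,Zhu} do not apply along this trajectory. We use instead a damping of order $1/2$, which is smoothing under the GCC. This phenomenon is known for the Schr\"odinger equation \cite{Aloui}, and our proof uses an escape function as in \cite{Doi}. We pass from damping to control by a variant of Russell's principle \cite{Russell}, and to the nonlinear problem by Nash--Moser iteration, as in \cite{Beauchard,BH}.

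Section~\ref{S2} collects the estimates for the DN map and proves the required well-posedness results. Section~\ref{S3} carries out the three steps just described and deduces Theorem~\ref{main}.

\section{Preliminaries}\label{S2}

\subsection{Function spaces}
We write $\|\cdot\|_s$ for the norm of $H^s(\T^d)$, $\la\cdot,\cdot\ra$ for the $L^2$ pairing, $\Pi$ for the projection onto constants, and $\Lambda=(1-\Delta)^{1/2}$. The norm of $\cH^s=H^{s+1}\times H^{s+1/2}$ is denoted by $\|\cdot\|_{(s)}$. On a compact time interval $I$ we use
\[
\cC^j=C^j(I;C^\infty(\T^d)),\qquad |v|_s=\max_{i\le j}\sup_{t\in I}\|\p_t^iv(t)\|_s,\qquad j=0,1.
\]
For $s\ge0$ we have the standard estimates
\begin{equation}\label{prod}
\begin{aligned}
\|hv\|_s&\le C_s(\|h\|_d\|v\|_s+\|h\|_{s+d}\|v\|_0),\\
\|[\Lambda^s,h]v\|_0&\le C_s(\|h\|_{d+1}\|v\|_{s-1}+\|h\|_{s+d}\|v\|_0).
\end{aligned}
\end{equation}

Our operators depend on a list $c$ of smooth coefficients, one of which is $\eta$. Put $[c]_s=1+\|c\|_s$, with a supremum in time if $c$ depends on time. The letter $r$ denotes a large number that is increased finitely many times and never depends on the order of differentiation $s$ or $k$. \emph{Constants may depend on upper bounds for $\|c\|_r$ and $1/\min(\eta-b)$, but on no higher norm of $c$.}

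A map $c\mapsto A(c)$ is \emph{tame} if $\|A(c)\|_s\le C_s[c]_{s+r}$ for all $s\ge0$. Compositions of tame maps are tame. If $A(c)f$ is tame in $(c,f)$ and linear in $f$, scaling gives
\begin{equation}\label{tamelin}
\|A(c)f\|_s\le C_s(\|f\|_{s+r}+\|c\|_{s+r}\|f\|_r).
\end{equation}
The same terminology applies to the norms $|\cdot|_s$.

We say that a linear operator $A=A(c)$ has \emph{order} $m\ge0$ if the first inequality below holds for all $s\ge0$, and that it is \emph{elliptic} if the second holds as well:
\begin{align*}
\|Av\|_s&\le C_s(\|v\|_{s+m}+[c]_{s+m+r}\|v\|_0),\\
\|v\|_{s+m}&\le C_s(\|Av\|_s+[c]_{s+m+r}\|v\|_0).
\end{align*}
For $\alpha,\delta>0$ and $\beta\ge0$, interpolation and Young's inequality give
\begin{equation}\label{interp}
\begin{aligned}
[c]_{r+\alpha}\|v\|_\beta&\le\delta\|v\|_{\alpha+\beta}+C_\delta[c]_{r+\alpha+\beta}\|v\|_0,\\
[c]_{r+\alpha}[c]_{r+\beta}&\le C[c]_{r+\alpha+\beta}.
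\end{aligned}
\end{equation}
Hence orders add under composition, and compositions of elliptic operators of positive order are elliptic, with no change in $r$.

\subsection{Known results}
Let
\[
|\xi|_\eta^2=|\xi|^2-\frac{(\nabla\eta\cdot\xi)^2}{1+|\nabla\eta|^2},\qquad
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]
The Hamiltonian flow of $|\xi|_\eta$ is the unit speed geodesic flow of the graph of $\eta$. For the next proposition, see \cite{AM,Lannes} and \cite[Chapter~7]{Taylor}.

\begin{prop}\label{known}
The operator $G(\eta)$ is a classical pseudodifferential operator with principal symbol $\lambda=(1+|\nabla\eta|^2)^{1/2}|\xi|_\eta$. Each of its seminorms is bounded in terms of $1/\min(\eta-b)$ and finitely many derivatives of $\eta$. The derivative of $G(\eta)\psi$ with respect to $\eta$, in the direction $\zeta$, is $-G(\eta)(B\zeta)-\dv(V\zeta)$.
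\end{prop}

The linearized curvature $K(\eta)=-\sigma H'(\eta)$ is a symmetric, nonnegative, elliptic operator in divergence form. Its principal symbol is $\kappa=\sigma(1+|\nabla\eta|^2)^{-1/2}|\xi|_\eta^2$, so that
\begin{equation}\label{symbol}
\lambda\kappa=\sigma|\xi|_\eta^3 .
\end{equation}

We also need a classical fact from topology \cite{Hirsch}; an explicit construction is given in \cite{Ferry}.

\begin{prop}\label{immersion}
For every $x_0\in\T^d$ there is a smooth immersion of $\T^d\setminus\{x_0\}$ into $\R^d$.
\end{prop}

Finally, we use a Nash--Moser theorem in essentially the form of \cite{SR}. We include the proof because the uniformity of the constants matters. Here $\mathbb E$ and $\mathbb F$ are products of the spaces $\cC^0$, $\cC^1$ and $C^\infty(\T^d)$, possibly restricted by zero mean or zero initial conditions. Their completions in the norm $|\cdot|_s$ are $\mathbb E_s$ and $\mathbb F_s$.

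\begin{lemma}\label{NM}
Let $r\ge1$, and let $\cP:\{v\in\mathbb E:|v|_{2r}<\delta\}\to\mathbb F$ be $C^2$ with $\cP(0)=0$. Suppose that $\cP'(v)$ has a linear right inverse $L(v)$ and that, for all $s\ge0$,
\begin{gather}
|\cP(v)|_s\le C_s(1+|v|_{s+r}),\quad |\cP'(v)h|_r\le C_0|h|_{2r},\quad |\cP''(v)(h,h)|_r\le C_0|h|_{2r}^2,\label{N1}\\
|L(v)f|_s\le C_s(|f|_{s+r}+|v|_{s+r}|f|_r).\label{N2}
\end{gather}
Put $s_0=19r+6$. There is $\delta_0>0$, depending only on $r$, $\delta$ and $(C_s)$, such that for $y\in\mathbb F_{s_0}$ with $|y|_{s_0}<\delta_0$ the equation $\cP(v)=y$ has a solution $v\in\mathbb E_{2r}$. If also $y\in\mathbb F_{2m+r}$, then $v\in\mathbb E_m$ and $|v|_m\le C|y|_r^{1/(8r+2)}$, where $C$ depends in addition on $m$ and on a bound for $|y|_{2m+r}$.
\end{lemma}

\begin{proof}
We may assume $y\ne0$. Define $\theta$ by $|y|_r=\theta^{-8r-2}$, so that $\theta$ is large, and put $\theta_k=\theta^{(3/2)^k}$. Let $J_k$ be the projection onto spatial frequencies $|\xi|\le\theta_k$. Extend $L(v)$ by continuity and set
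\[
v_0=0,\qquad h_k=L(v_k)(\cP(v_k)-y),\qquad v_{k+1}=v_k-J_kh_k.
\]
We show inductively that $e_k:=|\cP(v_k)-y|_r\le\theta_k^{-8r-2}$. If this holds up to $k$, then $|h_k|_0\le C\theta_k^{-8r-2}$ and $|J_kh_k|_{2r}\le C\theta_k^{-6r-2}$. In particular $|v_{k+1}|_{2r}<\delta$.

Whenever $y\in\mathbb F_{s+r}$, the hypotheses give $|h_k|_s\le C(1+|v_k|_{s+2r})$. Thus $A_k=\theta_k^{-4r-2}(1+|v_k|_{s+2r})$ satisfies $A_{k+1}\le C\theta_k^{-1}A_k$, and is bounded independently of $k$ and of $\theta\ge2$. Hence $|h_k|_s\le C\theta_k^{4r+2}$. With $s=18r+6$, Taylor's formula yields
\[
e_{k+1}\le C|(1-J_k)h_k|_{2r}+C|J_kh_k|_{2r}^2\le C\theta_k^{-12r-4}\le\theta_{k+1}^{-8r-2}.
\]
So $v_k$ converges in $\mathbb E_{2r}$ to a solution. Interpolating between the orders $0$ and $2m$ gives $|J_kh_k|_m\le C\theta_k^{-2r}$, which proves the last assertion.
\end{proof}

\subsection{The DN map}
Put $\tG=G(\eta)+\Pi$ and $\tK=K(\eta)+1$. For a fixed real $\chi\in C^\infty(\T^d)$ and a vector field $X\in\cC^0$, let
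\[
\sC=\chi(-\Delta)^{1/4}\chi,\qquad D_t=\p_t+X\cdot\nabla .
\]

\begin{lemma}\label{DN}
\begin{enumerate}
\item[(i)] The map $(\eta,\psi)\mapsto G(\eta)\psi$ is smooth, and it is tame together with each of its derivatives. The same holds for $B$, $V$, $N$ and $\cF$.
\item[(ii)] The operators $\tG$ and $\tK$ are symmetric and elliptic, of orders $1$ and $2$. They satisfy $\la\tG v,v\ra\simeq\|v\|_{1/2}^2$ and $\la\tK v,v\ra\simeq\|v\|_1^2$, and are automorphisms of $C^\infty(\T^d)$.
\item[(iii)] Let $\eta\in\cC^1$ and $c=(\eta,\p_t\eta,X)$. Then $[D_t,\tG]$ and $[\sC,\tG]$ have order $1$, while $[D_t,\tK]$ and $[\sC,\tK]$ have order $2$. Moreover, $[D_t,\tG]:H^{1/2}\to H^{-1/2}$ and $[D_t,\tK]:H^1\to H^{-1}$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Flatten the domain by $y=\eta+z(\eta-b)$ with $-1<z<0$, or by $y=\eta+z$ with $z<0$ in infinite depth. On the resulting strip $\mathcal S$, Laplace's equation becomes $\dv(A\nabla\Phi)=0$. The matrix $A$ is symmetric and uniformly elliptic, and it is a tame function of $\eta$, uniformly in $z$. Let $\|\cdot\|_{\mathcal S,s}$ be the norm of $L^2_zH^s_x$.

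Given $\psi$ and a vector field $\mathsf f$, let $\Phi$ be the function with $\nabla\Phi\in L^2$ and trace $\psi$ at $z=0$ for which
\begin{equation}\label{flux}
\la\mathcal G(\psi,\mathsf f),\Theta|_{z=0}\ra:=\int_{\mathcal S}(A\nabla\Phi+\mathsf f)\cdot\nabla\Theta
\end{equation}
vanishes whenever $\Theta|_{z=0}=0$. Then \eqref{flux} defines $\mathcal G(\psi,\mathsf f)$, and $G(\eta)\psi=\mathcal G(\psi,0)$. For $s\ge0$ we claim that
\begin{multline}\label{ell}
\|\nabla\Phi\|_{\mathcal S,s}+\|\mathcal G(\psi,\mathsf f)\|_{s-1/2}\\
\le C_s\big(\|\psi\|_{s+1/2}+\|\mathsf f\|_{\mathcal S,s}+[\eta]_{s+r}(\|\psi\|_{1/2}+\|\mathsf f\|_{\mathcal S,0})\big).
\end{multline}
Let $E=e^{z(-\Delta)^{1/2}}$, so that $\|\nabla E\varphi\|_{\mathcal S,s}\le C\|\varphi\|_{s+1/2}$ for all real $s$. The case $s=0$ is the Lax--Milgram theorem. For $s>0$, take $\Theta=\Lambda^{2s}(\Phi-E\psi)$, use \eqref{prod}, and absorb $\|\nabla\Phi\|_{\mathcal S,s-1}$ by interpolation. This bounds $\nabla\Phi$, and the choice $\Theta=E\varphi$ then bounds $\mathcal G$.

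The derivatives of $\Phi$ with respect to $\eta$ solve the same problem with zero trace, where $\mathsf f$ is built from derivatives of $A$ and lower derivatives of $\nabla\Phi$. So (i) follows from \eqref{ell} by induction.

By \eqref{ell} and \eqref{interp}, $\tG$ has order $1$. Its symmetry and coercivity follow from \eqref{flux} and the trace theorem. Taking $\mathsf f=0$ and $\Theta=\Lambda^{2s}\Phi$ gives
\[
\|\nabla\Phi\|_{\mathcal S,s}^2\le C_s\|G(\eta)\psi\|_{s-1/2}\|\psi\|_{s+1/2}+C_s[\eta]_{s+r}^2\|\psi\|_{1/2}^2 .
\]
Since $\|\psi\|_{s+1/2}\le C(\|\nabla\Phi\|_{\mathcal S,s}+\|\psi\|_0)$, ellipticity follows from \eqref{interp}. The same argument on $\T^d$ treats $\tK$, and (ii) is proved.

For (iii), let $\Phi$ and $\Theta$ be the harmonic extensions of $\psi$ and $\varphi$. Differentiating the identity $\la G\psi,\varphi\ra=\int_{\mathcal S}A\nabla\Phi\cdot\nabla\Theta$ along the field $(X,0)$ gives
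\[
[D_t,G]\psi+(\dv X)G\psi=\mathcal G(0,A'\nabla\Phi),\qquad A'=D_tA+(\dv X)A-AM-M^TA,
\]
where $M_{ij}=\p_i(X,0)_j$. Now \eqref{ell} proves both assertions on $[D_t,G]$. In particular, $[X\cdot\nabla,G]$ has order $1$. The identity
\[
[\chi,G]\p_j=[\chi\p_j,G]-\chi[\p_j,G]
\]
and the decomposition $v=\Pi v+\sum_j\p_j(\p_j\Delta^{-1}v)$ then show that $[\chi,G]$ has order $0$. If $\tau_h$ is translation by $h$, then
\[
\tau_hG\tau_{-h}-G=\int_0^1\tau_{\alpha h}[h\cdot\nabla,G]\tau_{-\alpha h}\,d\alpha,
\]
so $[\tau_h,G]$ has order $1$ with constants $O(\min(1,|h|))$. Since $(-\Delta)^{1/4}$ is a multiple of $\int_{\R^d}(1-\tau_h)|h|^{-d-1/2}\,dh$, the commutator $[(-\Delta)^{1/4},G]$ has order $1$. Hence so does $[\sC,G]$. Commutators with $\Pi$ have order $0$. The proof for $\tK$ is the same, using that $[D_t,K]$ and $[\chi,K]$ are differential operators of orders $2$ and $1$.
\end{proof}

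The next lemma is the counterpart for $G(\eta)$ of the unique continuation and Runge approximation properties in \cite{GSU}.

\begin{lemma}\label{UCP}
Let $\omega_0\subset\T^d$ be nonempty and open. If a distribution $\nu$ satisfies $\nu=G(\eta)\nu=0$ in $\omega_0$, then $\nu=0$. Consequently, the functions $G(\eta)\phi+\phi'$ with $\phi,\phi'\in C_c^\infty(\omega_0)$ are dense in $C^\infty(\T^d)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the graph of $\eta$, let $\mathcal O=\{y>b\}$, and write $\p_N=\p_y-\nabla\eta\cdot\nabla_x$ on $\Sigma$. For $f\in C_c^\infty(\mathcal O)$, let $W_f$ be the finite energy solution of $\Delta W_f=f$ in $\Omega_\eta$ that vanishes on $\Sigma$ and has zero normal derivative on the bottom. By elliptic regularity, $\mathcal T(f)=\la\nu,\p_NW_f\ra$ is a distribution on $\mathcal O$. It vanishes above $\Sigma$. For $\Theta\in C_c^\infty(\mathcal O)$, the function $W_{\Delta\Theta}$ equals $\Theta$ minus the harmonic extension of $\Theta|_\Sigma$. Thus
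\begin{equation}\label{DT}
\mathcal T(\Delta\Theta)=\la\nu,\p_N\Theta\ra-\la G(\eta)\nu,\Theta|_\Sigma\ra .
\end{equation}
So $\mathcal T$ is harmonic off $\Sigma$ and also across the part of $\Sigma$ over $\omega_0$. By analyticity, it is supported on $\Sigma$.

In the coordinates $(x,z)=(x,y-\eta)$ we can therefore write $\mathcal T=\sum_{k\le m}\mathcal T_k\otimes\delta^{(k)}(z)$. If $\mathcal T_m\neq0$, the top term of $\Delta\mathcal T$ is $(1+|\nabla\eta|^2)\mathcal T_m\otimes\delta^{(m+2)}$. But \eqref{DT} involves at most one transverse derivative. Hence $\mathcal T=0$, and \eqref{DT} with $\Theta|_\Sigma=0$ gives $\nu=0$. The density statement follows from the Hahn--Banach theorem.
\end{proof}

\subsection{Well-posedness}
It is convenient to insert a continuous factor $\mu(t)$ in front of $\cF$. Let $u\in\cC^1$ and $h=(\zeta,h_2)$, and introduce the good unknown $w=h_2-B\zeta$, as in \cite{Lannes}. By Proposition~\ref{known},
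\[
N'(u)h=V\cdot\nabla w+(V\cdot\nabla B)\zeta-B\big(G(\eta)w-\dv(V\zeta)\big).
\]
Hence, with $U=(\zeta,w)$,
\begin{equation}\label{good}
\p_th-\mu\cF'(u)h=(f_1,f_2)\quad\Longleftrightarrow\quad \sL U=(f_1,f_2-Bf_1),
\end{equation}
where $X=\mu V$, $a=\p_tB+\mu V\cdot\nabla B+\mu g$, and
\[
\sL U=\big(\p_t\zeta+\dv(X\zeta)-\mu G(\eta)w,\ \ D_tw+a\zeta+\mu K(\eta)\zeta\big).
\]
We study the damped system
\begin{equation}\label{lin}
\sL U+\vartheta(t)(0,\sC w)=f
\end{equation}
for arbitrary coefficients $c=(\eta,\p_t\eta,X,a)\in\cC^0$. No sign condition is imposed on $a$.

\begin{lemma}\label{linear}
Let $\mu$ and $\vartheta$ be continuous on $[0,T]$, with $0\le\vartheta\le1$. For $f\in\cC^0$ and smooth $U(0)$, system \eqref{lin} has a unique solution $U\in\cC^1$. For every integer $k\ge0$,
\begin{equation}\label{linest}
\sup_t\|U\|_{(3k)}\le C_k\Big(\|U(0)\|_{(3k)}+\sup_t\|f\|_{(3k)}+[c]_{3k+r}\big(\|U(0)\|_{(0)}+\sup_t\|f\|_{(0)}\big)\Big).
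\end{equation}
The constants depend on $\mu$ only through a bound for $|\mu|$. If $\vartheta=0$, the same holds backward in time.
\end{lemma}

\begin{proof}
Put $\mathcal JU=(-\tG w,\tK\zeta)$ and $\mathcal BU=(\zeta\dv X+\mu\Pi w,(a-\mu)\zeta)$. Then $\sL=D_t+\mu\mathcal J+\mathcal B$, and $\mathcal B$ has order $0$ on the scale $\cH^s$. The operator $\mathcal J$ is skew-symmetric for the inner product
\[
(U,U')_t=\la\tK\zeta,\zeta'\ra+\la\tG w,w'\ra,
\]
whose norm is equivalent to that of $\cH^0$. Commuting $\chi$ with $\tG$ and applying G\aa rding's inequality gives $\la\tG\sC w,w\ra\ge c_0\|\chi w\|_{3/4}^2-C\|w\|_{1/2}^2$ with $c_0>0$. By Lemma~\ref{DN}(iii), every solution of \eqref{lin} therefore satisfies
\begin{equation}\label{energy}
\frac d{dt}(U,U)_t+2c_0\vartheta\|\chi w\|_{3/4}^2\le2(f,U)_t+C\|U\|_{(0)}^2 .
\end{equation}
This proves \eqref{linest} for $k=0$, and uniqueness.

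The operator $\cM=-\mathcal J^2=\diag(\tG\tK,\tK\tG)$ commutes with $\mu\mathcal J$ and is elliptic of order $3$. Its commutators with $D_t$ and $\diag(0,\sC)$ have order $3$. Thus $U_k=\cM^kU$ solves \eqref{lin} with right-hand side $\cM^kf+f_k$, where
\begin{equation}\label{comm}
\begin{aligned}
\|f_k\|_{(0)}+\|U_k\|_{(0)}&\le C_k\big(\|U\|_{(3k)}+[c]_{3k+r}\|U\|_{(0)}\big),\\
\|U\|_{(3k+s)}&\le C_{k,s}\big(\|U_k\|_{(s)}+[c]_{3k+s+r}\|U\|_{(0)}\big),\qquad s\ge0 .
\end{aligned}
\end{equation}
Applying \eqref{energy} to $U_k$ and using Gronwall's inequality gives \eqref{linest}.

For existence, fix $k\ge1$ and use Galerkin's method with trigonometric polynomials and the inner product $(\cM^k\cdot,\cM^k\cdot)_t$. For fixed coefficients its norm is equivalent to that of $\cH^{3k}$. The preceding computation thus bounds the approximations in $L^\infty(0,T;\cH^{3k})$. This inner product equals $\la\cdot,\diag(\tK,\tG)\cM^{2k}\cdot\ra$, and the operator appearing here is an automorphism of $C^\infty$ that is $C^1$ in $t$. Hence a weak limit solves \eqref{lin}. Such solutions satisfy \eqref{energy}, so they coincide for all $k$ and belong to $\cC^1$. Reversing time only changes the signs of $\mu$, $X$ and $a$.
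\end{proof}

We now turn approximate solutions into exact ones. The parameter $\eps_j$ allows potentials of size $\eps_j^{-1}$ during a time of length $\eps_j^2$.

\begin{prop}\label{stab}
On the interval $[0,1]$, let $\eps_j\in(0,1]$, $\mu_j\in C([0,1])$, $P_j\in\cC^0$ and $u_j^a=(\eta_j^a,\psi_j^a)\in\cC^1$. Assume that
\begin{enumerate}
\item[(i)] $\eps_j^{-2}\mu_j$ and $1/(\eta_j^a-b)$ are uniformly bounded, and $\eta^a_j>b$;
\item[(ii)] $\eta_j^a$, $\eps_j\psi_j^a$, $\eps_j^{-1}\p_t\eta_j^a$ and $\p_t\psi_j^a$ are bounded in $\cC^0$;
\item[(iii)] the error $(e_j,e_j')=\p_tu_j^a-\mu_j\cF(u_j^a)-(0,P_j)$ satisfies $(\eps_j^{-1}e_j,e_j')\to0$ in $\cC^0$.
\end{enumerate}
Then, for large $j$, the equation $\p_tu_j=\mu_j\cF(u_j)+(0,P_j)$ has a solution $u_j\in\cC^1$ with $u_j(0)=u_j^a(0)$, and $u_j-u_j^a\to0$ in $\cC^1$.
\end{prop}

\begin{proof}
We drop the index $j$ and put $\hat\mu=\eps^{-2}\mu$. We seek $u=u^a+(\eps v_1,v_2)$ with $v\in\cC^1$ and $v(0)=0$. Then $\hat u:=(\eta,\eps\psi)$ equals $\hat u^a+\eps v$. Since $G(\eta)\psi$ is linear and $N$ is quadratic in $\psi$, the equation becomes
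\[
\cP(v):=\p_tv-\hat\cF(\hat u^a+\eps v)+\hat\cF(\hat u^a)=-(\eps^{-1}e,e'),
\]
where
\[
\hat\cF(\eta,\Psi)=\big(\hat\mu G(\eta)\Psi,\ -\hat\mu N(\eta,\Psi)+\mu(\sigma H(\eta)-g\eta)\big).
\]
By Lemma~\ref{DN}(i), \eqref{N1} holds uniformly in $j$.

To solve $\cP'(v)h=f$ with $h(0)=0$, put $\hat B=B(\hat u)$, $\hat V=V(\hat u)$, $\zeta=\eps h_1$ and $w=h_2-\hat Bh_1$. By \eqref{good}, the problem is $\sL(\zeta,w)=(\eps f_1,f_2-\hat Bf_1)$, with
\[
X=\eps\hat\mu\hat V,\qquad a=B'(\hat u)(\eps^{-1}\p_t\hat u)+\hat\mu\hat V\cdot\nabla\hat B+\mu g .
\]
By (ii), these coefficients are tame functions of $v$, uniformly in $j$. Lemma~\ref{linear} gives the same property for $(\zeta,w)$ as a function of $(v,f)$. We recover $h$ without dividing by $\eps$ from
\[
\p_th_1=f_1+\hat\mu\big(\eps G(\eta)w-\dv(\hat V\zeta)\big),\qquad h_2=w+\hat Bh_1,
\]
and we estimate $\p_th$ from the equation $\cP'(v)h=f$. Thus \eqref{N2} holds uniformly in $j$, by \eqref{tamelin}. Lemma~\ref{NM} and (iii) finish the proof.
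\end{proof}

Take $\eps_j=1$, let $\mu_j$ be a constant, and let $u_j^a$ be a given solution plus a small time-independent function. We obtain the following \emph{continuous dependence}. If $u$ is a controlled trajectory, then its pressure produces, from every state near $u(0)$, a controlled trajectory near $u$ on the same interval.

\section{Proof of Theorem \ref{main}}\label{S3}

The proof rests on three propositions. The first one uses the second order expansion and Runge approximation to shape the surface.

\begin{prop}\label{approx}
Let $u,v$ be states and let $T>0$. There are controlled trajectories of duration less than $T$ that start at $u$ and end arbitrarily close to $v$ in $C^\infty$, up to an additive constant in $\psi$.
\end{prop}

\begin{proof}
Write $u\leadsto_\tau v$ if there are controlled trajectories starting at $u$ whose durations tend to $\tau\ge0$ and whose final states tend to $v$ modulo constants in $\psi$. For fixed $u$, this relation is closed in $(\tau,v)$. By continuous dependence, $u\leadsto_\tau v$ and $v\leadsto_{\tau'}v'$ imply $u\leadsto_{\tau+\tau'}v'$.

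\smallskip\noindent\textbf{Step 1. Impulses in $\omega$.}
Let $\phi\in C_c^\infty(\omega)$, and let $\beta\in C_c^\infty(0,1)$ have integral $1$. Apply Proposition~\ref{stab} with
\[
\eps_j=1,\qquad \mu_j=1/j,\qquad P_j=\beta(t)\phi,\qquad u_j^a=\Big(\eta,\ \psi+\phi\int_0^t\beta\Big).
\]
After rescaling time to $[0,1/j]$, this gives
\begin{equation}\label{kick}
(\eta,\psi)\leadsto_0(\eta,\psi+\phi).
\end{equation}

\smallskip\noindent\textbf{Step 2. The second order term.}
Let $\eps\to0$, and apply Proposition~\ref{stab} with $\mu=\eps^2$, $P=0$ and
\[
\eta^a=\eta+\eps t\,G(\eta)\phi,\qquad \psi^a=\eps^{-1}\phi+\psi-tN(\eta,\phi).
\]
Conditions (i) and (ii) are clear. Condition (iii) holds because
\begin{align*}
\eps^{-1}e&=G(\eta)\phi-G(\eta^a)(\eps\psi^a),\\
e'&=N(\eta^a,\eps\psi^a)-N(\eta,\phi)+\eps^2\big(g\eta^a-\sigma H(\eta^a)\big).
\end{align*}
Hence the unforced flow takes $(\eta,\psi+\eps^{-1}\phi)$ to $(\eta,\psi+\eps^{-1}\phi-N(\eta,\phi))+o(1)$ in time $\eps^2$. We add $\eps^{-1}\phi$ beforehand and remove it afterwards by \eqref{kick}. Letting $\eps\to0$, we obtain
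\begin{equation}\label{quad}
(\eta,\psi)\leadsto_0(\eta,\psi-N(\eta,\phi)).
\end{equation}

\smallskip\noindent\textbf{Step 3. Arbitrary impulses.}
Given $h\in C^\infty(\T^d)$, add a constant so that $h>0$. By Lemma~\ref{UCP}, there are $\phi_j,\phi_j'\in C_c^\infty(\omega)$ such that
\[
h_j:=\frac{(G(\eta)\phi_j+\phi_j')^2}{2(1+|\nabla\eta|^2)}\to h\quad\text{in }C^\infty(\T^d).
\]
By \eqref{N}, $h_j+N(\eta,\phi_j)$ belongs to $C_c^\infty(\omega)$. So \eqref{kick} and \eqref{quad} give $(\eta,\psi)\leadsto_0(\eta,\psi+h_j)$, and then
\begin{equation}\label{allkick}
(\eta,\psi)\leadsto_0(\eta,\psi+h).
\end{equation}

\smallskip\noindent\textbf{Step 4. Moving the surface.}
Let $0<\tau<T$. On $[0,\tau]$, let $\bar\eta$ be the affine path between the elevations of $u$ and $v$, and put $\bar\psi=(G(\bar\eta)+\Pi)^{-1}\p_t\bar\eta$. Then $\bar u=(\bar\eta,\bar\psi)$ solves \eqref{WW} for some smooth pressure $\bar P$, which need not be localized.

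Let $\alpha$ be continuous and $1$-periodic with mean $1$, positive on $(0,\frac12)$ and zero on $[\frac12,1]$. For $0\le t\le1$, set
\begin{gather*}
p_j(t)=\tau\int_0^t\alpha(jt')\,dt',\qquad q_j(t)=\tau\int_0^t\alpha(jt'+\tfrac12)\,dt',\\
\mu_j=p_j',\qquad P_j=q_j'\,\bar P(q_j),\qquad u_j^a=\bar u(p_j)+\Big(0,\int_{p_j}^{q_j}\bar P\Big).
\end{gather*}
Then $\p_tu_j^a=\mu_j\cF(\bar u(p_j))+(0,P_j)$ and $|p_j-q_j|\le\tau/j$. Proposition~\ref{stab} with $\eps_j=1$ gives exact solutions $u_j$ with $u_j(0)=\bar u(0)$ and $u_j(1)\to\bar u(\tau)$.

The interval $[0,1]$ splits into $2j$ pieces. On those where $q_j'=0$, the function $u_j$ is a reparametrized unforced solution, and the durations of these solutions add up to $\tau$. On the others $\mu_j=0$, so $\eta$ is constant and only $\psi$ changes. By \eqref{allkick}, we have $\bar u(0)\leadsto_\tau u_j(1)$, and hence $\bar u(0)\leadsto_\tau\bar u(\tau)$. Two more applications of \eqref{allkick} give $u\leadsto_\tau v$.
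\end{proof}

The second proposition provides the surface that we want to reach.

\begin{prop}\label{surface}
For every nonempty open set $\omega_0\subset\T^d$ there is a state $(\eta_*,0)$, with $\|\eta_*\|_{L^\infty}$ as small as we wish, such that $\eta_*$ satisfies the GCC in $\omega_0$. The GCC then holds for all surfaces close to $\eta_*$ in $C^\infty$.
\end{prop}

\begin{proof}
Let $\mathcal K=(\T^d\setminus\omega_0)\times[-1,1]$. Consider smooth maps $\rho:\T^d\times\R\to\R^k$ that are submersions near $\mathcal K$. A \emph{trapped geodesic} of $\rho$ is a unit speed geodesic $\gamma:\R\to\mathcal K$ of a level set of $\rho$. Equivalently, $|\dot\gamma|=1$, $\rho\circ\gamma$ is constant, and $\ddot\gamma$ lies in the span of $\nabla\rho_1,\dots,\nabla\rho_k$. Put $f_n(z)=n^{-1}\sin(n^2z)$.

\smallskip\noindent\textbf{Step 1. One corrugation.}
Suppose that $k\ge2$ and that $\rho$ has no trapped geodesic. We claim that for large $n$ the same is true of
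\[
\rho^n=\big(\rho_1,\dots,\rho_{k-2},\ \rho_{k-1}+f_n(\rho_k)\big),
\]
which is again a submersion near $\mathcal K$. Assume that this fails for infinitely many $n$. The initial conditions of the trapped geodesics of $\rho^n$ form a compact, flow invariant set. Choose a trapped geodesic $\gamma_n$ for which $\rho_k(\gamma_n(0))$ is maximal, and put
\[
z_n(t)=\rho(\gamma_n(t))-\rho(\gamma_n(0)).
\]
The last component of $\dot z_n(0)$ vanishes by maximality. Since $\rho^n\circ\gamma_n$ is constant, it follows that $\dot z_n(0)=0$.

We next show that $z_n\to0$ locally uniformly. Its first $k-2$ components vanish, and component $k-1$ is at most $2/n$ in size. The function $f_n(\rho_k\circ\gamma_n)$ differs from $-\rho_{k-1}\circ\gamma_n$ by a constant, so its derivative is bounded independently of $n$. On the other hand, the variation of $f_n$ over an interval of length $\ell$ is at least $2n\ell/\pi-2/n$. Hence the last component of $z_n(t)$ is $O((1+|t|)/n)$.

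Let $\mathsf P$ be the orthogonal projection onto $\ker d\rho$, a smooth matrix function near $\mathcal K$. Put $p_n=\mathsf P\dot\gamma_n$ and $q_n=\dot\gamma_n-p_n$. Then $q_n=d\rho^T(d\rho\,d\rho^T)^{-1}\dot z_n$, and so $q_n(0)=0$. Since $\mathsf P\ddot\gamma_n=0$,
\begin{equation}\label{pdot}
\dot p_n=(\p_{\dot\gamma_n}\mathsf P)\dot\gamma_n ,
\end{equation}
which is bounded independently of $n$. Using $|p_n|^2+|q_n|^2=1$ and $\mathsf P(\p\mathsf P)\mathsf P=0$, we find
\[
\frac d{dt}|q_n|^2=-2p_n\cdot(\p_{\dot\gamma_n}\mathsf P)q_n=h(\gamma_n,p_n)\cdot\dot z_n+O(|q_n|^2),
\]
where $h$ is smooth and independent of $n$. The function $h(\gamma_n,p_n)$ has bounded derivative and $z_n\to0$. An integration by parts therefore gives, on bounded intervals,
\[
|q_n(t)|^2\le o(1)+C\Big|\int_0^t|q_n|^2\Big| .
\]
By Gronwall's inequality, $q_n\to0$ locally uniformly.

A subsequence of $(\gamma_n,p_n)$ now converges locally uniformly to a pair $(\gamma,p)$ with $\gamma(\R)\subset\mathcal K$, $\dot\gamma=p=\mathsf Pp$ and $|p|=1$. By \eqref{pdot}, $\dot p=(\p_p\mathsf P)p$, so that $\mathsf P\ddot\gamma=0$. Thus $\gamma$ is a trapped geodesic of $\rho$, a contradiction.

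\smallskip\noindent\textbf{Step 2. Iteration.}
By Proposition~\ref{immersion} and a cutoff, there is a smooth map $\varphi:\T^d\to\R^d$ that is an immersion near $\T^d\setminus\omega_0$. The map $\rho=(y,\varphi(x))$ has discrete level sets near $\mathcal K$, and hence has no trapped geodesic. Applying Step~1 $d$ times, we obtain a scalar function $y+f_n(\tilde\varphi(x))$ without trapped geodesics. Here $\tilde\varphi$ is smooth and $n$ is as large as we wish.

Let $\eta_*$ be $-f_n(\tilde\varphi)$ minus its mean. Then $|\eta_*|\le2/n$, so $\eta_*>b$ for large $n$. Its graph is a level set of the function just constructed, and therefore no complete geodesic of the graph avoids $\omega_0$. By compactness, there is $\ell$ such that every geodesic segment of length $\ell$ passes over $\omega_0$. This property persists under small perturbations of $\eta_*$.
\end{proof}

The third proposition gives exact controllability near any trajectory that visits both the rest state and such a surface.

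\begin{prop}\label{local}
Let $\omega_0\Subset\omega$ be nonempty and open, and let $\bar u$ be a controlled trajectory on $[0,T]$. Suppose that, for some $0<t_0<t_*<T$, we have $\bar u=0$ on $[0,t_0]$ and $\bar\eta(t_*)$ satisfies the GCC in $\omega_0$. Then there are $s_0$ and $\delta_0>0$ such that any states $u_0,u_1$ with
\[
\|u_0-\bar u(0)\|_{s_0}+\|u_1-\bar u(T)\|_{s_0}<\delta_0
\]
are joined by a controlled trajectory on $[0,T]$. Given $m$, the same holds for $u_0,u_1\in H^s$ with elevations of mean zero, if $s$ is large enough. In that case $u\in C^1([0,T];H^m)$ and $P\in C([0,T];H^m)$.
\end{prop}

\begin{proof}
Choose $\chi\in C_c^\infty(\omega)$ equal to $1$ on $\omega_0$, and $\vartheta\in C_c^\infty((0,T);[0,1])$ equal to $1$ on $[t_0/2,t_*]$. We consider the operator $\sL$ of \eqref{good}, with $\mu=1$, at any $u\in\cC^1$ for which $|u-\bar u|_r$ is small. Its coefficients $c$ are tame functions of $u$.

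Let $R$ and $S$ be the maps $U(0)\mapsto U(T)$ for \eqref{lin} with $f=0$, without and with the damping term respectively. Let $\Gamma p$ be the value at time $T$ of the solution of $\sL U=(0,\vartheta\chi p)$ with $U(0)=0$. The mean of $\zeta$ is conserved in all three problems. We work in the subspaces $\cH^s_0\subset\cH^s$ on which it vanishes.

\smallskip\noindent\textbf{Step 1. An escape function.}
In this step $\eta=\bar\eta(t_*)$. Let $x(t)$ be the projection of the unit speed geodesic issued from $(x,\xi)$. By the GCC, there are $\ell,c_1>0$ such that $\int_0^\ell\chi^2(x(t))\,dt\ge c_1$ for all $(x,\xi)$. The function
\[
q_0(x,\xi)=\int_0^\ell(\ell-t)\chi^2(x(t))\,dt
\]
is homogeneous of degree $0$. An integration by parts gives $\{|\xi|_\eta,q_0\}\ge c_1-\ell\chi^2$, where $\{f,h\}=\p_\xi f\cdot\p_xh-\p_xf\cdot\p_\xi h$. Hence $q=c_1^{-1}(q_0(x,\xi)-q_0(x,-\xi))$ is odd in $\xi$ and satisfies $\{|\xi|_\eta,q\}\ge2-C\chi^2$. Define
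\[
\alpha=q|\xi|_\eta^{3/2},\qquad \beta=\frac{\{\alpha,\kappa\}}{2\kappa}+|\xi|_\eta^{1/2}.
\]
By \eqref{symbol},
\begin{equation}\label{signs}
\begin{aligned}
\tfrac12\{\alpha,\kappa\}-\beta\kappa&=-\kappa|\xi|_\eta^{1/2},\\
\tfrac12\{\alpha,\lambda\}+\beta\lambda&=\lambda|\xi|_\eta^{1/2}\big(1-\tfrac32\{|\xi|_\eta,q\}\big)\le\lambda|\xi|_\eta^{1/2}(-2+C\chi^2).
\end{aligned}
\end{equation}
Since $\alpha$ is odd and $\beta$ is even in $\xi$, there are real pseudodifferential operators $Q_1=-Q_1^*$ and $Q_0=Q_0^*$ with principal symbols $i\alpha$ and $\beta$. Put $Q=Q_1+Q_0$. This operator has order $3/2$ and is fixed from now on.

The symmetric parts of $-\tK Q$ and $Q\tG$ have the left-hand sides of \eqref{signs} as principal symbols. Their strict signs persist, with slightly worse constants, for all surfaces near $\bar\eta(t_*)$. Choose $t_1\in(t_0,t_*)$ close to $t_*$. By Proposition~\ref{known} and G\aa rding's inequality, there is $c_2>0$ such that, for $t\in[t_1,t_*]$ and uniformly in $u$,
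\begin{equation}\label{garding}
\la Q\tG w,w\ra-\la Q\zeta,\tK\zeta\ra\le-c_2\|U\|_{(1/4)}^2+C\|\chi w\|_{3/4}^2+C\|U\|_{(0)}^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2. The damped flow is smoothing.}
We prove that
\begin{equation}\label{smooth}
\|SY\|_{(3k)}\le C_k[c]_{3k+r}\|Y\|_{(0)},\qquad k\ge1 .
\end{equation}
Let $U$ solve \eqref{lin} on $[t_1,t_*]$, where $\vartheta=1$. Then
\[
\frac d{dt}\la Q\zeta,w\ra=\la Q\tG w,w\ra-\la Q\zeta,\tK\zeta\ra-\la Q\zeta,\sC w\ra+O\big(\|U\|_{(0)}^2+\|U\|_{(0)}\|f\|_{(0)}\big).
\]
Here the transport terms belong to the remainder because $[X\cdot\nabla,Q]$ has order $3/2$. We also have $|\la Q\zeta,\sC w\ra|\le C\|\zeta\|_{5/4}\|\chi w\|_{3/4}$. For a small fixed $\delta>0$, the quantity
\[
\mathcal E(U)=(U,U)_t+\delta\la Q\zeta,w\ra
\]
is equivalent to $\|U\|_{(0)}^2$. Combining \eqref{energy} and \eqref{garding} with Young's inequality gives
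\begin{equation}\label{gain}
\frac d{dt}\mathcal E(U)+c_3\|U\|_{(1/4)}^2\le C\big(\|U\|_{(0)}^2+\|f\|_{(0)}^2\big),\qquad c_3>0 .
\end{equation}

Now let $U$ be the damped solution with $f=0$ and $U(0)=Y$, so that $\|U(t)\|_{(0)}\le C\|Y\|_{(0)}$. Apply \eqref{gain} to $U_k=\cM^kU$ and use \eqref{comm}. For some $c_k'>0$ we obtain
\[
\frac d{dt}\mathcal E(U_k)+c_k'\|U\|_{(3k+1/4)}^2\le C_k\|U\|_{(3k)}^2+C_k[c]_{3k+r}^2\|Y\|_{(0)}^2 .
\]
Multiply this by $(t-t_1)^n$, where $n=12k+1$, and integrate over $[t_1,t_*]$. The terms containing $\|U\|_{(3k)}^2$, including the one from the derivative of the weight, are absorbed by means of
\[
(t-t_1)^{n-1}\|U\|_{(3k)}^2\le C\big((t-t_1)^n\|U\|_{(3k+1/4)}^2\big)^{1-1/n}\|U\|_{(0)}^{2/n}.
\]
We conclude that $\mathcal E(U_k(t_*))\le C_k[c]_{3k+r}^2\|Y\|_{(0)}^2$. Then \eqref{smooth} follows from \eqref{comm} and from \eqref{linest} on $[t_*,T]$.

\smallskip\noindent\textbf{Step 3. A dense set of reachable states.}
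Take $u=\bar u$. We show that the states $\Gamma p$, with $p\in C_c^\infty((t_0/2,t_0)\times\omega_0)$, are dense in $\cH^3_0$. On $[0,t_0]$ the system reads
\[
\p_tU=\mathcal AU+(0,p),\qquad \mathcal A(\zeta,w)=\big(G(0)w,\ (\sigma\Delta-g)\zeta\big).
\]
Let $\mathcal R$ be the closure in $C^\infty$ of the space of resulting states $U(t_0)$. Replacing $p$ by $\p_tp$ shows that $\mathcal A\mathcal R\subset\mathcal R$. Concentrating $p$ near $t_0$ shows that $(0,\phi)\in\mathcal R$ for $\phi\in C_c^\infty(\omega_0)$. So $\mathcal R$ contains
\[
\big(0,\ \phi+(\sigma\Delta-g)G(0)\phi'\big),\qquad \phi,\phi'\in C_c^\infty(\omega_0).
\]
Suppose that a distribution $\nu$ annihilates all these second components. Then $\nu=0$ in $\omega_0$, and $\nu'=(\sigma\Delta-g)\nu$ satisfies $\nu'=G(0)\nu'=0$ in $\omega_0$. Lemma~\ref{UCP} gives $\nu'=0$. Hence $\nu$ is analytic, and so $\nu=0$.

Thus $\mathcal R$ contains $(0,w)$ and $\mathcal A(0,w)=(G(0)w,0)$ for every smooth $w$. These span all smooth pairs whose first component has mean zero. The claim follows because the undamped evolution from $t_0$ to $T$ is an automorphism of $\cH_0^3$.

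\smallskip\noindent\textbf{Step 4. Exact control of the linearized system.}
For smooth $Y$, let $(\zeta,w)$ be the damped solution with initial value $R^{-1}Y$, and put $p_Y=(-\Delta)^{1/4}(\chi w)$. Subtracting this solution from the undamped one with the same initial value gives
\[
\Gamma p_Y=Y-SR^{-1}Y .
\]
By \eqref{smooth}, $SR^{-1}$ is compact on $\cH_0^3$. By Step~3, we can choose finitely many smooth controls $p_i$ and bounded functionals $\ell_i$ on $\cH_0^3$ such that the operator
\[
ZY=SR^{-1}Y-\sum_i\ell_i(Y)\Gamma p_i
\]
has norm at most $1/4$ on $\cH^3_0$ when $u=\bar u$. We keep $p_i$ and $\ell_i$ fixed as $u$ varies. By \eqref{linest}, \eqref{smooth} and \eqref{interp},
\begin{equation}\label{Z}
\|ZY\|_{(3k)}\le C_k[c]_{3k+r}\|Y\|_{(3)} .
\end{equation}

Apply \eqref{linest} with $k=0$ to the difference of the solutions for $u$ and for $\bar u$. Since $\sL(u)-\sL(\bar u)$ has norm $O(|u-\bar u|_r)$ from $\cH^3$ to $\cH^0$, the same bound holds for $Z(u)-Z(\bar u)$. By \eqref{Z}, this difference is also uniformly bounded from $\cH_0^3$ to $\cH^6$. Interpolation shows that $Z(u)$ has norm at most $1/2$ on $\cH^3_0$ if $|u-\bar u|_r$ is small.

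Given a smooth target $Y_1\in\cH^3_0$, set
\[
Y=(I-Z)^{-1}Y_1,\qquad p=p_Y+\sum_i\ell_i(Y)p_i .
\]
From $Y=Y_1+ZY$ and \eqref{Z}, we see that $Y$ is smooth and
\[
\|Y\|_{(3k)}\le\|Y_1\|_{(3k)}+C_k[c]_{3k+r}\|Y_1\|_{(3)} .
\]
Moreover, $\Gamma p=(I-Z)Y=Y_1$. By Lemma~\ref{linear}, the control $p\in\cC^0$ is a tame function of $(u,Y_1)$, and it is linear in $Y_1$.

\smallskip\noindent\textbf{Step 5. The nonlinear problem.}
For $(v,p)\in\cC^1\times\cC^0$, put
\[
\cP(v,p)=\big(\p_tv-\cF(\bar u+v)+\cF(\bar u)-(0,\vartheta\chi p),\ v(0),\ v(T)\big).
\]
In the domain and in the target, all components corresponding to the elevation are required to have mean zero. Condition \eqref{N1} follows from Lemma~\ref{DN}(i).

To construct a right inverse of $\cP'(v,p)$, pass to the good unknown by \eqref{good}, with $u=\bar u+v$. Solve the uncontrolled problem with the given source and initial value by Lemma~\ref{linear}. Then correct its final value by Step~4. All these operations are tame, so \eqref{N2} holds by \eqref{tamelin}.

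Lemma~\ref{NM}, with $y=(0,u_0-\bar u(0),u_1-\bar u(T))$, now gives the required solution $\bar u+v$ with the asserted regularity. Its pressure is $\bar P+\vartheta\chi p$, where $\bar P$ is the pressure of $\bar u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a nonempty open set $\omega_0\Subset\omega$.

\smallskip\noindent\textbf{Step 1. The reference trajectory.}
Remain at rest on $[0,T/4]$. Then use Proposition~\ref{approx} to steer the fluid, in time less than $T/4$, close to the state $(\eta_*,0)$ of Proposition~\ref{surface}. This gives a controlled trajectory $\bar u$ on $[0,T_1]$, with $T_1<T/2$, whose surface satisfies the GCC in $\omega_0$ at times near $T_1$. By Proposition~\ref{local}, there are neighborhoods $\mathcal U$ of $0$ and $\mathcal V$ of $\bar u(T_1)$ such that every state in $\mathcal U$ can be steered exactly to every state in $\mathcal V$ in time $T_1$.

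\smallskip\noindent\textbf{Step 2. Smooth states.}
We work modulo constants in $\psi$. By continuous dependence at the rest solution, there is a neighborhood $\mathcal U'$ of $0$ from which the unforced solution exists on $[0,T]$ and stays in $\mathcal U$. Proposition~\ref{approx} steers $u_0$ into $\mathcal U'$ in a time $T_2<T/4$.

System \eqref{WW} is invariant under $(t,\eta,\psi,P)\mapsto(-t,\eta,-\psi,P)$. Apply Proposition~\ref{approx} from $(\eta_1,-\psi_1)$ to $(\bar\eta(T_1),-\bar\psi(T_1))$, and reverse time. We obtain a controlled trajectory of duration $T_3<T/4$ from some $u'\in\mathcal V$ exactly to $u_1$.

Now steer $u_0$ into $\mathcal U'$, wait for the time $T-T_1-T_2-T_3$, steer exactly to $u'$ by Step~1, and continue to $u_1$. The pressures vanish near the junctions, so the result is a controlled trajectory on $[0,T]$. This proves (a).

\smallskip\noindent\textbf{Step 3. Small data of finite regularity.}
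By (a), we can extend $\bar u$ to a controlled trajectory on $[0,T]$ that ends at $(0,\psi_*)$ for some constant $\psi_*$. Proposition~\ref{local}, applied to this trajectory with the data $u_0$ and $u_1+(0,\psi_*)$, proves (b).
\end{proof}

\end{document}
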